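# Near-Optimal Queueing Network Controls in Almost-Polynomial Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We give an approximation scheme for long-run average cost scheduling in open multiclass queueing networks with Poisson arrivals and exponential service times. The routing and the number of bottleneck stations are arbitrary. Let $n$ bound the number of job classes and the magnitudes of the network data. For each fixed $\varepsilon>0$, our policy costs at most $1+\varepsilon$ times the optimum plus a polynomial in $n$, and each decision takes $n^{O(\log\log n)}$ arithmetic operations. Neither the additive term nor the operation count depends on the load. The additive term can be dropped once the spare capacity of the busiest station is below an inverse polynomial in $n$.

The main tool is a dimension reduction theorem for nonnegative functions on Gaussian space. It allows a controller to plan as if the noise of the whole network had polylogarithmic rank.

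## 1 Introduction

Can a large, heavily loaded queueing network be controlled almost optimally with moderate computation? Gluzman's dissertation [14] and the paper of Dai and Gluzman [11] start from this long-standing question. They show that proximal policy optimization finds excellent policies in experiments. Their theory bounds the effect of one policy update. It does not bound the distance from the optimum or the work needed to approach it. In this paper we obtain both bounds, for a different algorithm that uses the network parameters.

Later work on reinforcement learning gives optimality gaps for tabular natural policy gradient [20], and convergence to stationary points within a parametrized policy class [24]. The first method stores a decision for every state, and the second gives no comparison with the optimal policy.

Heavy traffic theory replaces the network by a Brownian control problem [15] and implements its solution through discrete reviews [16]. The resulting policies are asymptotically optimal under complete resource pooling [4], and discounted value functions converge much more generally [9]. Grid methods for the Brownian problem take time exponential in the number of bottlenecks. Neural network methods reach dimension 50 in experiments [2, 3], where near-optimality in the network remains a conjecture [2]. Exact optimal control of closed networks is EXP-complete [21].

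A discretized Brownian control problem is a convex multistage stochastic program. The standard bounds for such programs are exponential in the state dimension or in the number of stages [18], or else in the inverse accuracy per stage [25]. In our problem all three quantities grow polynomially with the network. To our knowledge, no published method guarantees a factor $1+\varepsilon$ for general networks in time subexponential in the number of bottlenecks.

The paper makes three contributions.

1. In Section 2 we state the approximation scheme (Theorem 1). It competes with all policies, needs no resource pooling condition, and allows the stations to have very different spare capacities.
2. In Section 3 we construct a linear map that replaces Gaussian noise by low-rank noise. Both the map and its adjoint preserve nonnegativity up to an error $\zeta$, with a rank polynomial in $\log(1/\zeta)$ (Theorem 2).
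3. In Section 4 we define a small convex program and prove that it satisfies a Bellman inequality for the original noise (Theorem 3). Section 5 turns its solutions into a network policy.

Several ingredients have precedents. Polynomial decision rules appear in [5]. Smoothing, truncation and Lindeberg's replacement argument are used as in [19], and our map is a U-statistic approximation of Wiener chaos as in [12]. Ghazi, Kamath and Raghavendra [13] proved an analogue of the Johnson–Lindenstrauss lemma for Gaussian polynomials. Their target dimension is exponential in the degree and polynomial in $1/\zeta$, which is too large for our purpose. Our program borrows from information relaxations [7] and ex ante relaxations [1].

### 1.1 Notation

We write $|\cdot|$ for the Euclidean or Hilbert–Schmidt norm, $\|\cdot\|_p$ for the $L^p$ norm, and $\|\cdot\|=\|\cdot\|_2$. Vector inequalities and the parts $x^\pm\ge0$ are taken coordinatewise. The vector of ones is $\mathbf 1$. The letter $c$ and the symbol $O(\cdot)$ refer to absolute constants. An *operation* is a real arithmetic operation, a comparison, a square root, or a draw of a standard normal variable.

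## 2 Control of multiclass queueing networks

### 2.1 The control problem

The network has $J$ job classes, each served at one single-server station. The $0$–$1$ matrix $C$ records which station serves which class. Class $j$ has Poisson arrival rate $\lambda_j\ge 0$, service rate $\mu_j$ and holding cost rate $h_j$. The routing matrix $R$ is substochastic, and $I-R$ is invertible. Put
$$
K=(I-R^\top)\operatorname{diag}(\mu),\qquad M=CK^{-1}\ge0,\qquad a^*=K^{-1}\lambda,\qquad \rho=Ca^*.
$$
We assume that $\delta:=1-\max_\ell\rho_\ell>0$, and we set $\theta=(\mathbf 1-\rho)/\delta\ge\mathbf 1$.

A policy is a predictable, possibly randomized, allocation process $a(s)\ge0$ with $Ca(s)\le\mathbf 1$. Class $j$ completes services at rate $\mu_ja_j(s)1\{Q_j(s)>0\}$, where $Q$ is the jobcount vector. In the uniformized model of [14], one realizes an allocation by selecting class $j$ with probability $a_j$ at each transition. With $B_j(s)=\int_0^sa_j1\{Q_j>0\}$, we have
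$$
Q(s)=Q(0)+K\big(a^*s-B(s)\big)+\Xi(s), \tag{2.1}
$$
where $\Xi$ is a martingale that the controller can observe. The long-run average cost of a policy $\pi$ is
$$
\eta_\pi=\limsup_{s\to\infty}\frac1s\,\mathbb E\int_0^sh\cdot Q(u)\,du .
$$
We let $\eta^*$ be its infimum over all policies and initial states.

Let $q=(I-R^\top)^{-1}\lambda$. The network has *size at most* $n$, where $n\ge2$, if
$$
J\le n,\qquad 1\le h_j\le n,\qquad 1/n\le q_j<\mu_j\le n,\qquad [(I-R)^{-1}]_{ij}\le n
$$
for all $i,j$. These conditions put no lower bound on $\delta$.

**Theorem 1.** *There is an absolute constant $c$ with the following property. For a network of size at most $n$ and $\varepsilon\in(0,1/2]$, let $N=n/\varepsilon$. One can construct a randomized discrete-review policy $\pi$ such that, from every initial state,*
$$
\eta_\pi\le(1+\varepsilon)\eta^*+N^{c}.
$$
*If $\delta\le N^{-c}$, then $\eta_\pi\le(1+\varepsilon)\eta^*$. The construction and each review take at most*
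$$
N^{\,c\,\varepsilon^{-1}\log(\varepsilon^{-1}\log N)} \tag{2.2}
$$
*operations. For fixed $\varepsilon$, this is $n^{O(\log\log n)}$.*

It suffices to prove the theorem for $\varepsilon\le1/100$ with $1+O(\varepsilon)$ in place of $1+\varepsilon$.

We write $x\lesssim y$ when $x\le N^{c}y$ for an absolute constant $c$. Let $A$ be a power of two in $[N^{c_1},2N^{c_1})$. No exponent hidden in $\lesssim$ depends on $c_1$, so we can fix $c_1$ large enough that every hidden factor is at most $A^{1/2}$. The parameters of the scheme are
$$
\Delta=A^{-4},\qquad T=A^{10},\qquad \Lambda=A^{15},\qquad b_\ell=\min\{(1-\varepsilon)\Delta\theta_\ell,\ A^{13}\}.
$$
The scaled optimal cost is $\nu=\delta\eta^*$. The lemmas of this section are proved in Appendix A.

**Lemma 1.** *The constant allocation $a^*+(\delta/J)\mathbf 1$ has average cost at most $n^3/\delta$, so $\nu\le n^3$. If $\delta\le A^{-1000}$, then $1\lesssim\nu$.*

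The constant allocation satisfies Theorem 1 when $\delta>A^{-1000}$. **From now on we assume $\delta\le A^{-1000}$.** By Lemma 1, any error that is $\lesssim1/A$ is at most $\varepsilon\nu$.

### 2.2 A Gaussian model

An *event* is an arrival to a given class, or a service completion of a given class with a given destination. Let event $e$ have jump vector $v_e$, and let $r_e$ be its rate under $a^*$ when no buffer is empty. Let $\Sigma$ be the matrix with columns $\sqrt{r_e}\,v_e$. It has $d\le J(J+2)$ columns. Put $\sigma=\sqrt\Delta\,\Sigma$.

Under any policy, the Burkholder–Davis–Gundy inequality gives, conditionally on the history at time $s$,
$$
\Big\|\sup_{u\le\tau}|\Xi(s+u)-\Xi(s)|\Big\|_{10}\lesssim\sqrt\tau\qquad(\tau\ge1). \tag{2.3}
$$

**Lemma 2.** *Fix a policy and a period of length $\tau$. Let $B$ be the vector of busy times in the period, and let $Y$ be the increment of $\delta\Xi$. Using additional independent randomness, one can define at the end of the period a standard normal $\xi\in\mathbb R^d$, independent of the history before the period, such that*
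$$
\mathbb E|Y-\delta\sqrt\tau\,\Sigma\xi|\lesssim\delta\big(1+(\mathbb E|B-a^*\tau|)^{1/2}\big).
$$

The next lemma is the only property of the optimal cost that we use, apart from Lemma 1.

**Lemma 3.** *Let $T_0\in[T,2T]$ be an integer, and let $\xi_1,\dots,\xi_{T_0}$ be independent standard normal vectors. There are functions $y_r(\xi_1,\dots,\xi_r)\in\mathbb R_+^J$ with $y_0=0$, $|y_r|\le2A^{12}$ and $|y_{T_0}|\le2A^2$, such that*
$$
\sum_{r=1}^{T_0}\mathbb E\,h\cdot y_r\le(1+O(\varepsilon))\nu T_0,
$$
$$
\sum_{r=1}^{T_0}\Big\|\Big(M\big(y_r-y_{r-1}-(1+\varepsilon)^2\sigma\xi_r\big)+\frac b{1+2\varepsilon}\Big)^-\Big\|^2\lesssim A^{-6}. \tag{2.4}
$$

Here $y_r$ represents a scaled jobcount vector, and (2.4) says that the stations almost respect their capacities.

## 3 Dimension reduction for the noise

Let $I$ be a finite set of times. Let $\xi_s\in\mathbb R^d$, $g_s\in\mathbb R^m$ $(s\in I)$ and $Z\in\mathbb R^{d\times m}$ have independent standard normal entries. We call $Z$ a *frame*. Our aim is to replace every $\xi_s$ by $Zg_s/\sqrt m$, with the same frame at all times.

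We write $:\!\prod_l\xi_{s_l,j_l}\!:$ for a Wick monomial, in which each power of a coordinate is replaced by the monic Hermite polynomial of that degree. The Ornstein–Uhlenbeck operator $U_\varrho$ multiplies Wick monomials of degree $k$ by $\varrho^k$. It is an averaging operator for $0\le\varrho\le1$.

We use hypercontractivity [17]: $\|U_\varrho y\|_q\le\|y\|_p$ if $1<p\le q$ and $\varrho^2\le(p-1)/(q-1)$. In particular, a polynomial of degree at most $k$ with values in a Hilbert space satisfies
$$
\|y\|_q\le(q-1)^{k/2}\|y\|\qquad(q\ge2). \tag{3.1}
$$

For $0\le\varrho\le1$, define a linear map from functions of $\xi$ to functions of $(Z,g)$ by
$$
\Phi_\varrho:\!\prod_{l=1}^k\xi_{s_l,j_l}\!:\ =\Big(\frac\varrho{\sqrt m}\Big)^k\sum_{i_1,\dots,i_k\text{ distinct}}\ \prod_{l=1}^kZ_{j_l,i_l}\,g_{s_l,i_l}. \tag{3.2}
$$
It is an $L^2$ contraction, as shown in Appendix B. For distinct $i_1,\dots,i_k$, its adjoint is given by
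$$
\Phi^*_\varrho\Big[f(Z):\!\prod_{l}g_{s_l,i_l}\!:\Big]=\Big(\frac\varrho{\sqrt m}\Big)^k\sum_{j_1,\dots,j_k}\mathbb E\Big[f(Z)\prod_lZ_{j_l,i_l}\Big]:\!\prod_l\xi_{s_l,j_l}\!:. \tag{3.3}
$$
The result is zero if two indices $i_l$ coincide. Both maps preserve constants and means, and
$$
\Phi_\varrho\xi_s=\varrho Zg_s/\sqrt m,\qquad \Phi_\varrho^*(Zg_s/\sqrt m)=\varrho\xi_s. \tag{3.4}
$$
They therefore carry linear dynamics from one noise model to the other exactly. Neither map is an averaging operator, but both nearly preserve inequalities.

**Theorem 2.** *Let $\chi,\zeta\in(0,1/2)$, $0\le\varrho\le1-\chi$ and $m\ge c\chi^{-24}\log^{18}(7/\zeta)$. For $\Gamma=\Phi_\varrho$ and for $\Gamma=\Phi_\varrho^*$, every square integrable $y$ satisfies*
$$
\|(\Gamma y)^-\|\le\|y^-\|+\zeta\|y\|. \tag{3.5}
$$

The rank $m$ depends on neither $d$ nor $|I|$. The proof is in Appendix B. By Minkowski's inequality, (3.5) extends to vector functions and to functions of additional independent variables.

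## 4 Planning with low-rank noise

### 4.1 Features and plans

Set
$$
D=\lceil200\varepsilon^{-1}\ln A\rceil,\qquad\kappa=1+\frac{\varepsilon}{4\log_2T+4},\qquad\alpha=\frac\varepsilon{1+\ln T}.
$$
Let $m$ be the least rank allowed by Theorem 2 for $\chi=1-1/\kappa$ and $\zeta=A^{-100}$.

Partition $\{0,\dots,T\}$ from left to right into integer intervals of the form $[u,\lfloor(1+\alpha/13)u\rfloor]$. The first is $\{0\}$, and there are $O(\alpha^{-1}\log T)$ in all. Let $\mathcal B$ consist of the functions that equal a monomial of degree at most $200D\log_2A$ on one of these intervals and vanish elsewhere. Then
$$
m,\ |\mathcal B|\le(\varepsilon^{-1}\log N)^{O(1)}. \tag{4.1}
$$

A *scheme at time $t$* partitions $\{t+1,\dots,T\}$ into intervals. Each interval $I$ has an amplitude $w_I\in[1,2]$ and one of two types:

- On a *full* interval, the noise at time $s$ is $\omega_s=w_I\xi_s$.
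- On a *framed* interval, it is $\omega_s=w_IZ_Ig_s/\sqrt m$. Different intervals have independent frames.

Let $e_{s,j}$ stand for $\xi_{s,j}$ on full intervals and for $g_{s,j}$ on framed intervals. A *feature at time $s$* is either the constant $1$ or a sum
$$
\sum_{t<t_1\le\dots\le t_k\le s}1\{t_1=u\}\prod_{l=1}^k\Big[1\{t_l\in I_l\}\,\varphi_l(t_{l+1}-t_l)\Big]\ :\!\prod_{l=1}^ke_{t_l,j_l}\!:\ , \tag{4.2}
$$
where $t_{k+1}=s$. It is specified by an order $1\le k\le D$, a time $u$, intervals $I_l$ of the scheme, functions $\varphi_l\in\mathcal B$ and coordinates $j_l$.

A *plan* is a sequence $x=(x_t,\dots,x_T)$ of random vectors in $\mathbb R^J$. Each $x_s$ is a linear combination of the features at time $s$, with coefficients that are square integrable functions of all the frames. In particular, $x_t$ depends on the frames only.

Let $\beta_s=A^{-25}$ for $s<T$, and let $\beta_T=A^5$. Define
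$$
f_s(x)=h\cdot x+\Lambda|x^-|^2+\frac{|h|^2}\Lambda+\beta_s|x|^2,\qquad \psi(y)=\Lambda|(My+b)^-|^2.
$$
These functions are convex, and
$$
f_s(x)\ge h\cdot x^++\tfrac34\Lambda|x^-|^2+\beta_s|x|^2. \tag{4.3}
$$
The cost of a plan from position $z\in\mathbb R^J$ is
$$
\mathcal J_t(z;x)=\psi(\mathbb Ex_t-z)+\sum_{s=t}^T\mathbb Ef_s(x_s)+\sum_{s=t+1}^T\mathbb E\,\psi(x_s-x_{s-1}-\sigma\omega_s). \tag{4.4}
$$
The first term involves only the mean of $x_t$ over the frames. This is what will let us discard all frames after every decision.

The *canonical scheme* at time $t$ consists of the maximal dyadic intervals $(i2^k,(i+1)2^k]$ contained in $(t,T]$. All of them are framed, and an interval of length $2^k$ has amplitude $\kappa^{2k+1}$. For this scheme, let
$$
V_t(z)=\min_x\mathcal J_t(z;x).
$$
Strong convexity gives a unique minimizer. We denote the mean of its first component by $\bar x_t(z)$.

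### 4.2 A guarantee for re-solving

The lemmas of this section are proved in Appendix C.

**Lemma 4.** *Apply one of the following maps, in the variables of one interval, to every component of a plan $x$:*

- *$\Phi_\varrho$ with $\varrho\le1/\kappa$ on a full interval, which becomes framed;*
- *$\Phi^*_\varrho$ with $\varrho\le1/\kappa$ on a framed interval, which becomes full;*
- *$U_\varrho$ with $\varrho\le 1$ on a full interval, which stays full.*

*Multiply the amplitude of that interval by $\varrho$, and suppose it remains at least $1$. The result $x'$ is a plan for the new scheme, $\mathbb Ex'_t=\mathbb Ex_t$, and*
$$
1+\mathcal J_t(z;x')\le(1+A^{-40})\big(1+\mathcal J_t(z;x)\big).
$$

**Theorem 3.** *Let $t<T$, let $x$ be a plan for the canonical scheme at time $t$, and put $\bar x=\mathbb Ex_t$. For a standard normal $\xi\in\mathbb R^d$,*
$$
\psi(\bar x-z)+f_t(\bar x)+\mathbb E\big[1+V_{t+1}(\bar x+\sigma\xi)\big]\le(1+A^{-30})\big(1+\mathcal J_t(z;x)\big). \tag{4.5}
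$$

*Proof.* Let the first interval $I$ of the scheme have length $2^k$. Applying $\Phi^*_{1/\kappa}$ makes it full, with amplitude $\kappa^{2k}$.

Split $I$ into $\{t+1\}$ and consecutive dyadic intervals of lengths $2^l$, $0\le l<k$. The indicators in (4.2) split accordingly, so we still have a plan. Apply $\Phi_\varrho$ with $\varrho=\kappa^{2l+1-2k}\le1/\kappa$ on the interval of length $2^l$. Then apply $U_\varrho$ with $\varrho=\kappa^{-2k}$ on $\{t+1\}$.

We have used Lemma 4 at most $\log_2T+2$ times. Hence the resulting plan $x'$ has $\mathbb Ex'_t=\bar x$, and $1+\mathcal J_t(z;x')$ is at most the right side of (4.5). Its noise at time $t+1$ is $\xi_{t+1}$, and its later intervals form the canonical scheme at time $t+1$.

Now fix $\xi_{t+1}=\xi$. In (4.2), the factors at time $t+1$ become constants. The function of the gap between $t+1$ and the earliest remaining factor is a linear combination of indicators of that factor's time. Thus $(x'_{t+1},\dots,x'_T)$ is a canonical plan at time $t+1$, and it bounds $V_{t+1}(\bar x+\sigma\xi)$ from above.

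Jensen's inequality over the frames gives $f_t(\bar x)\le\mathbb Ef_t(x'_t)$ and
$$
\psi\big(\mathbb E[x'_{t+1}\mid\xi]-\bar x-\sigma\xi\big)\le\mathbb E\big[\psi(x'_{t+1}-x'_t-\sigma\xi)\mid\xi\big].
$$
Averaging over $\xi$ shows that the left side of (4.5) is at most $1+\mathcal J_t(z;x')$. ∎

Each time index has its frame replaced only $O(\log T)$ times, which is why amplitudes below $1+\varepsilon$ suffice. The maps $\Phi_\varrho$ and $\Phi^*_\varrho$ occur only in the analysis and are never computed.

### 4.3 Quality and cost of planning

**Lemma 5.** *The canonical scheme at time $0$ has a plan $x$ with $x_0=0$ and $\mathcal J_0(0;x)\le(1+O(\varepsilon))\nu T$.*

**Lemma 6.** *Given $t$ and $z$, one can compute, within the operation bound (2.2), a random vector $\hat x$ with*
$$
\|\hat x-\bar x_t(z)\|_4\le A^{-100}(1+|z|).
$$

## 5 The control policy

Let $\gamma=\varepsilon/\max_\ell(M\mathbf 1)_\ell$. The policy steers the scaled jobcounts toward targets $x_t$. It also reserves enough capacity to drain any excess over the targets at rate $\gamma$.

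> **Algorithm 1.** Repeat the following cycle of $T+1$ periods, each of length $\tau=\Delta/\delta^2$.
>
> Set $x_0=z_0=0$. For $t=0,\dots,T$:
>
> 1. Put $y_t=x_t-z_t$, $v_t=(My_t+b)^-$ and
> $$a'=a^*+\frac\delta\Delta\Big(K^{-1}(\gamma\Delta\mathbf 1-y_t)-C^\top v_t\Big).$$
> 2. During period $t+1$, use the allocation $a'$ if $|a'-a^*|\le\sqrt\delta$, and use $a^*$ otherwise.
> 3. If $t<T$, observe the increment $Y_{t+1}$ of $\delta\Xi$ over the period and set $z_{t+1}=x_t+Y_{t+1}$. Compute $x_{t+1}$ by applying Lemma 6 to $(t+1,z_{t+1})$.

The allocations used are nonnegative because $a^*_j\ge n^{-2}\ge\sqrt\delta$. They respect capacity because
$$
Ca'\le\rho+(\delta/\Delta)(\varepsilon\Delta\mathbf 1+b)\le\rho+\delta\theta=\mathbf 1 .
$$
The next lemma is proved in Appendix D.

**Lemma 7.** *Conditionally on any history at the start of a cycle,*
$$
\sum_t\mathbb E\,h\cdot x_t^+\le(1+O(\varepsilon))\nu T,\qquad\sum_t\big(\|x_t^-\|^2+\|v_t\|^2\big)\lesssim A^{-5},
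$$
$$
\|x_T\|^2\lesssim A^5,\qquad\max_t\|y_t\|_4\lesssim A^{32}.
$$

*Proof of Theorem 1.* The operation count is Lemma 6, so it remains to bound the cost.

**One cycle.** Start the clock at the beginning of a cycle, and condition on the earlier history. Let $X(s)=\delta Q(s/\delta^2)$ for $0\le s\le H:=(T+1)\Delta$.

If no buffer were empty, the drift of $X$ over period $t+1$ would total $y_t-\gamma\Delta\mathbf 1+r_t$. Here $r_t=KC^\top v_t$ when $a'$ is used. When $a'$ is rejected, $|r_t|\lesssim1+|y_t|$, and rejection implies $1\lesssim(\sqrt\delta/\Delta)(1+|y_t|)$. Lemma 7 gives
$$
\sum_t\mathbb E|r_t|^2\lesssim A^{-5}+\frac\delta{\Delta^2}\sum_t\mathbb E(1+|y_t|)^4\lesssim A^{-5}. \tag{5.1}
$$

Let $\Xi^*$ be the largest displacement of $\delta\Xi$ from its value at the start of the current period, over the whole cycle. By (2.3), $\|\Xi^*\|_{10}\lesssim T^{1/10}\sqrt\Delta=1/A$. Define
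$$
\Omega=\sum_t\big(|r_t|-\gamma\Delta/2\big)^+,\qquad\Theta=\Omega+4\Xi^*+\max_t|x_t^-|.
$$
We have $\Omega\le\sum_t|r_t|^2/(2\gamma\Delta)$ and $\Omega^2\le(T+1)\sum_t|r_t|^2$. Therefore
$$
\mathbb E\Theta\lesssim1/A,\qquad\mathbb E\Theta^2\lesssim A^5. \tag{5.2}
$$

Let $x(s)$ move linearly from $x_{t-1}$ to $x_t$ during period $t+1$, with $x_{-1}=0$. For $t\ge1$ we have $x_t-x_{t-1}=y_t+Y_t$. Hence the accumulated moves $y_t$ and the scaled martingale together stay within $2\Xi^*$ of $x(s)$.

While buffer $j$ is nonempty, it loses no service. Service lost at other buffers only reduces its inflow. Over an interval of length $u$ on which buffer $j$ is nonempty, $X_j-x_j$ therefore increases by at most $-\gamma u/2+\Omega+4\Xi^*$. This bound includes the jump that starts the interval. When buffer $j$ is empty, $X_j-x_j\le\max_t|x_t^-|$. With $e=\max_jX_j(0)$, we obtain
$$
X_j(s)\le x_j(s)+(e-\gamma s/2)^++\Theta\qquad(0\le s\le H). \tag{5.3}
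$$

**Successive cycles.** Put $\bar e=(e-\gamma H/2)^+$ and $S=\int_0^H(e-\gamma s/2)^+ds$. Then $\bar e^2=e^2-\gamma S$ and $\bar e\le S/H$.

By (5.3), the next cycle starts with a value $e'\le\bar e+\Theta+|x_T|$. Since $\mathbb E(\Theta+|x_T|)^2\lesssim A^5$ and $H\ge A^6$,
$$
\mathbb E(e')^2\le e^2-\gamma S/2+N^cA^5.
$$
Summing over cycles shows that the long-run average of $\mathbb ES$ per cycle is $\lesssim A^5\le H/A$, from every initial state.

Finally, $\int_0^Hh\cdot x(s)\,ds\le\Delta\sum_th\cdot x_t^+$. Integrating (5.3) and using (5.2) and Lemma 7 gives
$$
\delta\eta_\pi\le(1+O(\varepsilon))\nu+N^c/A\le(1+O(\varepsilon))\,\delta\eta^*. \qquad∎
$$

## 6 Conclusion

In heavy traffic, scheduling within a fixed relative error of the optimum takes almost-polynomial time in every open Markovian multiclass network of polynomially bounded data. The number of bottlenecks does not cause exponential growth.

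Theorem 1 is a complexity result. We have not optimized its exponents, and Algorithm 1 is not practical with these constants. It requires known parameters, and outside heavy traffic its additive term may dominate. The factor $\log\log n$ in the exponent arises because each of the $O(\varepsilon^{-1}\log N)$ factors in a feature has polylogarithmically many choices. We do not know whether it can be removed. Routing decisions and general service distributions also remain to be treated.

## Appendix A. Proofs for Section 2

**Proof of Lemma 1.** Under the constant allocation the buffers form a Jackson network. Buffer $j$ has stationary mean $Ja_j^*/\delta$, which gives the first claim.

For the second claim, fix any policy and a station $\ell$ with $\rho_\ell=1-\delta$. Let $M_\ell$ be the corresponding row of $M$, and put $S=M_\ell(\Xi(s+\tau)-\Xi(s))$ for $\tau\ge1$. The arrivals alone give
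$$
\mathbb ES^2\ge\tau\sum_j\lambda_jM_{\ell j}^2\ge\frac{\tau\rho_\ell^2}{\sum_j\lambda_j}\ge\frac{\tau}{4n^2}.
$$
By (2.3) and Hölder's inequality, $\mathbb ES^+=\frac12\mathbb E|S|\ge N^{-c}\sqrt\tau$. By (2.1), $M_\ell Q(s+\tau)\ge S^+-\delta\tau$. Taking $\sqrt\tau=N^{-c}/(2\delta)$ gives $\mathbb EM_\ell Q(s+\tau)\ge N^{-2c}/(4\delta)$ for every $s$. Since $M_\ell Q\lesssim h\cdot Q$, the claim follows. ∎

**Proof of Lemma 2.** The event counts have continuous compensators and no common jumps. Let $S_e$ be the increment of the compensator of event $e$ over the period. Stop the counts at the end of the period and append independent Poisson processes.

By the multivariate time change theorem [8], the counts in the period are $\Pi_e(S_e)$, where the $\Pi_e$ are independent unit Poisson processes, independent of the earlier history. Each $S_e$ is a bounded stopping time of a filtration in which $\Pi_e$ is Poisson. With $\tilde\Pi_e(s)=\Pi_e(s)-s$, the martingale isometry gives
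$$
\mathbb E\big(\tilde\Pi_e(S_e)-\tilde\Pi_e(r_e\tau)\big)^2=\mathbb E|S_e-r_e\tau|\lesssim\mathbb E|B-a^*\tau|.
$$
By the $L^1$ Berry–Esseen theorem [10], the Wasserstein distance between $\tilde\Pi_e(s)$ and $N(0,s)$ is bounded by an absolute constant. Couple each $\tilde\Pi_e(r_e\tau)$ independently with $\sqrt{r_e\tau}\,\xi_e$. The lemma follows from $Y=\delta\sum_ev_e\tilde\Pi_e(S_e)$. ∎

**Proof of Lemma 3.** Put
$$
w=\frac{(1+\varepsilon)^4(1+2\varepsilon)}{1-\varepsilon},\qquad\Delta_0=\frac{(1+\varepsilon)^4\Delta}{w^2},\qquad\tau_0=\frac{\Delta_0}{\delta^2}.
$$
Choose a policy with average cost at most $(1+\varepsilon)\eta^*$, and let $X_r=\delta Q(s_0+r\tau_0)$. Averaging over $s_0$ shows that some $s_0$ satisfies
$$
\frac1{T_0}\sum_{r=1}^{T_0}\mathbb E\,h\cdot X_r+\varepsilon\,\mathbb E\,h\cdot(X_0+X_{T_0})\le(1+4\varepsilon)\nu. \tag{A.1}
$$
By (2.1) and (2.3), each of these periods has $\mathbb E|B-a^*\tau_0|\lesssim T/\delta$. Lemma 2 and the capacity constraint $CB\le\tau_0\mathbf 1$ give
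$$
M\big(X_r-X_{r-1}-\sqrt{\Delta_0}\,\Sigma\xi_r-e_r\big)+\Delta_0\theta\ge0,\qquad\mathbb E|e_r|\lesssim\sqrt{\delta T}. \tag{A.2}
$$

Replace $X_r$ and $e_r$ by their conditional expectations given $\xi=(\xi_1,\dots,\xi_{T_0})$. Then $X_r$ depends only on $\xi_1,\dots,\xi_r$, because later noise is independent of the history. Replace $X_0$ by $0$, which preserves (A.2) because $M\ge0$. Consider the event
$$
\mathcal E=\Big\{|X_{T_0}|\le A^2,\quad\sum_r(|X_r|+|\xi_r|)\le A^{12},\quad\sum_r|e_r|\le A^{-3}\Big\}.
$$
Markov's inequality gives $\mathbb P(\mathcal E^c)\lesssim A^{-2}$.

We use Talagrand's inequality in its triangular form [6, 23]. The increasing triangular map from the standard Gaussian law to another law has mean squared displacement at most twice the relative entropy of that law. Hence there is a sequence $\xi'$ with the law of $\xi$ given $\mathcal E$, such that $\xi'_r$ depends only on $\xi_1,\dots,\xi_r$ and
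$$
\mathbb E|\xi'-\xi|^2\le2\ln(1/\mathbb P(\mathcal E))\lesssim A^{-2}.
$$

Set $y_r=wX_r(\xi')$. The pointwise bounds hold because $\xi'\in\mathcal E$. The cost bound follows from (A.1), since conditioning multiplies it by at most $1/\mathbb P(\mathcal E)$. Moreover,
$$
M\big(y_r-y_{r-1}-(1+\varepsilon)^2\sigma\xi'_r-we_r(\xi')\big)+\frac b{1+2\varepsilon}\ge0 .
$$
In coordinates with $b_\ell<A^{13}$, this is (A.2) multiplied by $w$. In the other coordinates it holds because the first term is $\lesssim A^{12}$ in absolute value. The sum in (2.4) is therefore $\lesssim\Delta A^{-2}+A^{-6}\lesssim A^{-6}$. ∎

## Appendix B. Proof of Theorem 2

Let $\phi_i=(Z_{j,i}g_{s,i})_{s,j}$ for $1\le i\le m$. These vectors are independent and centered, with identity covariance. Put $u=\varrho/\sqrt m$.

For a polynomial $p$, let $P(w)=\mathbb Ep(w+\xi)$. This transform sends Wick monomials to ordinary monomials, so
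$$
\|p\|^2=\sum_k\frac{|\nabla^kP(0)|^2}{k!},\qquad\Phi_\varrho p=(\mathsf A_1\cdots\mathsf A_mP)(0),\qquad\mathsf A_i=1+u\,\partial_{\phi_i}.
$$
On expanding the product, the terms indexed by different subsets of $\{1,\dots,m\}$ are orthogonal. Thus
$$
\|\Phi_\varrho p\|^2=\sum_k\binom mku^{2k}|\nabla^kP(0)|^2\le\|U_\varrho p\|^2, \tag{B.1}
$$
and $\Phi_\varrho$ extends to a contraction on $L^2$.

It suffices to prove
$$
\|(\Phi_\varrho x)^-\|\le\zeta\qquad\text{for all }x\ge0\text{ with }\|x\|\le1. \tag{B.2}
$$
Indeed, for $y\ge0$ this gives
$$
\|(\Phi_\varrho^*y)^-\|=\sup_{x\ge0,\ \|x\|\le1}-\mathbb E[y\,\Phi_\varrho x]\le\zeta\|y\|.
$$
For either map, (3.5) then follows from $(\Gamma y)^-\le(\Gamma y^+)^-+|\Gamma y^-|$.

Set
$$
L=10\chi^{-1}\ln(7/\zeta),\qquad k_0=\lceil12L/\chi\rceil,\qquad r^2=\chi/(40L).
$$
Let $x_1=x+e^{-L}$. Let $p$ be its projection onto polynomials of degree at most $k_0$, with transform $P$. For nonzero $F$, define
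$$
[F]^2=\sum_k\frac{r^{2k}|\nabla^kF(0)|^2}{k!},\qquad\Psi(F)=\exp\big(-LF(0)/[F]\big).
$$
The norm $[\,\cdot\,]$ is a Hilbert norm, and $F(0)/[F]$ is the cosine of the angle between $F$ and the constant $1$. In particular, $e^{-L}\le\Psi\le e^L$.

**Step 1: Gaussian directions.** Let $G_1,\dots,G_m$ be independent standard normal vectors, and put
$$
\mathsf B_i=\exp\big(u\,\partial_{G_i}-\tfrac12u^2\,\nabla\!\cdot\!\nabla\big).
$$
The operators $\mathsf A_i$ and $\mathsf B_i$ all commute and are invertible on polynomials of degree at most $k_0$. With $G=m^{-1/2}\sum_iG_i$ and $\varsigma^2=1-\varrho^2\ge\chi$, write
$$
f_G(w)=\mathbb E_\xi f(w+\varrho G+\varsigma\xi).
$$
Then $\mathsf B_1\cdots\mathsf B_mP=p_G$.

Let $X(\xi)=x_1(\varrho G+\varsigma\xi)$, with norms of $X$ taken over $\xi$. Comparing Hermite coefficients gives $[(x_1)_G]=\|U_{r/\varsigma}X\|$. The same comparison gives
$$
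\mathbb E\,[(x_1-p)_G]^2=\big\|U_{\sqrt{\varrho^2+r^2}}(x_1-p)\big\|^2\le4(1-\chi/2)^{k_0}\le4e^{-6L}.
$$
Also $\mathbb E\|X\|^2\le4$. Outside an event of probability $8e^{-2L}$, we therefore have $\|X\|\le e^L$ and $[(x_1-p)_G]\le e^{-2L}$.

We always have $(x_1)_G(0)=\|X\|_1\ge e^{-L}$. Outside the exceptional event, hypercontractivity and interpolation yield
$$
[(x_1)_G]\le\|X\|_{1+r^2/\varsigma^2}\le\|X\|_1\big(\|X\|/\|X\|_1\big)^{2r^2/\varsigma^2}\le e^{1/10}\|X\|_1 .
$$
It follows that $p_G(0)/[p_G]\ge1/2$ there. Hence
$$
\mathbb E\Psi(\mathsf B_1\cdots\mathsf B_mP)\le e^{-L/2}+8e^{-L}\le9e^{-L/2}. \tag{B.3}
$$

**Step 2: replacement with a relative error.** Fix a polynomial $F$ of degree at most $k_0$ with $[F]=1$, and put $v^2=k_0/(mr^2)$. Our choice of $m$ makes both $L^2v$ and $mL^6v^3$ smaller than any prescribed absolute constant.

Every polynomial $F'$ of degree at most $k_0$ satisfies $\sum_j[\partial_jF']^2\le(k_0/r^2)[F']^2$. Consequently:

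- $(\mathsf A_i-1)F$ is a centered polynomial of degree two in $(Z,g)$, with mean squared norm at most $v^2$.
- $(\mathsf B_i-1)F$ is a sum of orthogonal Hermite components in $G_i$ of orders $k\ge1$, with mean squared norms at most $v^{2k}/k!$.
- The component of order one has the same covariance as $(\mathsf A_i-1)F$.

By (3.1), either increment $E$ satisfies $\|[E]\|_q\le2qv$ for $2\le q\le4L$.

The first three derivatives of the map $F'\mapsto F'(0)/[F']$ are bounded by an absolute constant on $\{[F']\ge1/2\}$. Taylor's formula therefore gives
$$
\frac{\Psi(F+E)}{\Psi(F)}=1+\ell_1(E)+\ell_2(E,E)+O\big(L^3[E]^3+e^{2L}1\{[E]>1/L\}\big).
$$
Here $\ell_1$ and $\ell_2$ are linear and bilinear forms, depending only on $F$, with norms $O(L)$ and $O(L^2)$. Markov's inequality with $q=2L+3$ gives
$$
e^{2L}\,\mathbb P([E]>1/L)\le e^{2L}(8L^2v)^{2L+3}\le(8L^2v)^3.
$$
For both increments the linear term has mean zero. The means of the quadratic terms are $O(L^2v^2)$ and differ by $O(L^2v^4)$. Thus
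$$
\mathbb E\Psi(\mathsf A_iF)\le\big(1+O(L^6v^3)\big)\,\mathbb E\Psi(\mathsf B_iF). \tag{B.4}
$$

By scale invariance, (B.4) holds for every nonzero $F$ of degree at most $k_0$. Since the operators commute, we may condition on all factors but one and apply (B.4). After $m$ replacements, (B.3) gives
$$
\mathbb P(\Phi_\varrho p\le0)\le\mathbb E\Psi(\mathsf A_1\cdots\mathsf A_mP)\le18e^{-L/2}.
$$

**Step 3: the negative part.** We have $\Phi_\varrho=U_{\sqrt\varrho}\Phi_1$, where $U$ acts on $(Z,g)$. Hypercontractivity and (B.1) give $\|\Phi_\varrho p\|_{2+\chi}\le\|p\|\le2$. By Hölder's inequality,
$$
\|(\Phi_\varrho p)^-\|\le2(18e^{-L/2})^{\chi/5}\le4e^{-L\chi/10}.
$$
By (B.1), $\|\Phi_\varrho(p-x)\|\le e^{-L}+2(1-\chi)^{k_0}\le3e^{-L}$. Hence $\|(\Phi_\varrho x)^-\|\le7e^{-L\chi/10}=\zeta$, which is (B.2). ∎

## Appendix C. Proofs for Section 4

**Proof of Lemma 4.** The labels $I_l$ in (4.2) determine which factors lie in the chosen interval. The coefficients in (3.2) and (3.3) do not depend on the times of those factors, and the same is true for $U_\varrho$. Each map therefore sends plans to plans.

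Denote the map by $\Gamma$. It preserves means and contracts $L^2$ norms. The first term of (4.4) and the linear costs are unchanged, and the terms $\beta_s\|x_s\|^2$ do not increase.

Apart from constants, the remaining terms have the form $\Lambda\|y^-\|^2$, where $y=x_s$ or $y=M(x_s-x_{s-1}-\sigma\omega_s)+b$. By (3.4), the corresponding expression for $x'$ is $\Gamma y$. Inequality (3.5), which also holds for $U_\varrho$, gives
$$
\|(\Gamma y)^-\|^2\le(1+\zeta)\|y^-\|^2+2\zeta\|y\|^2 .
$$
By (4.3), the sum of $\|y\|^2$ over these terms is $\lesssim A^{25}\mathcal J_t+TA^{26}$. The total increase is therefore $\lesssim\zeta A^{51}(1+\mathcal J_t)$, and $\zeta=A^{-100}$. ∎

**Proof of Lemma 5.** We insert random amounts of fictitious time between real periods. This makes the Hermite coefficients of a policy smooth in the gaps between their time indices.

**Step 1: the time change.** Let $\ell_1,\ell_2,\dots$ be independent compound Poisson variables, with jumps of size $j$ at intensity $\alpha/j^2$ for $1\le j\le T$. Then $\mathbb E\ell_t\le\varepsilon$. Put
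$$
S_t=\sum_{s\le t}(1+\ell_s),\qquad p_u(r)=\mathbb P(S_u=r).
$$
We claim that, for every $r$, some function $u\mapsto\tilde p_u(r)$ in the span of $\mathcal B$ satisfies
$$
|p_u(r)-\tilde p_u(r)|\le3A^{-200D}\qquad(0\le u\le T). \tag{C.1}
$$

Fourier inversion gives
$$
p_u(r)=\frac1{2\pi}\int_{-\pi}^\pi e^{-u\vartheta(w)-irw}\,dw,\qquad\vartheta(w)=-iw+\alpha\sum_{j\le T}\frac{1-e^{ijw}}{j^2}.
$$
We have $|\vartheta(w)|\le2|w|$ and $\operatorname{Re}\vartheta\ge0$. If $|w|\ge\pi/T$, the terms with $j\le\pi/|w|$ give $\operatorname{Re}\vartheta(w)\ge\alpha|w|/\pi$.

Let $u_0$ be the left endpoint of a partition interval, and put $a=\alpha u_0|w|/\pi$. For all $|w|\le\pi$ and all $u$ in that interval,
$$
|e^{-u_0\vartheta}|\le e^{1-a},\qquad|(u-u_0)\vartheta|\le a/2 .
$$
The Taylor polynomial of degree $k-1$ of $e^{-u\vartheta}$ at $u_0$ thus has error at most $e^{1-a}(a/2)^k/k!\le e\,2^{-k}$. This proves (C.1).

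**Step 2: a smoothed policy.** By Markov's inequality, $\mathbb P(S_T\le(1+2\varepsilon)T)\ge1/2$. Choose $T_0\in[T,(1+2\varepsilon)T]$ with $p_T(T_0)\ge1/T$, and condition on $S_T=T_0$. Exchangeability then gives $\mathbb E(1+\ell_t)=T_0/T\le1+2\varepsilon$.

Take $y$ from Lemma 3. Supply it with the real noise $\xi_t$ at index $S_t$, and with independent normal vectors at all other indices. Define $x_t=\mathbb E[y_{S_t}\mid\xi]$. This sequence is adapted and nonnegative, and
$$
x_0=0,\qquad|x_t|\le2A^{12},\qquad|x_T|\le2A^2,\qquad\sum_t\mathbb E\,h\cdot x_t\le(1+O(\varepsilon))\nu T .
$$

Let $v_r$ be the negative part in (2.4). Sum over $S_{t-1}<r\le S_t$ and take the conditional expectation. The fictitious noise has mean zero, so
$$
M\big(x_t-x_{t-1}-(1+\varepsilon)^2\sigma\xi_t\big)+b\ \ge\ -\mathbb E\Big[\sum_{S_{t-1}<r\le S_t}v_r\,\Big|\,\xi\Big].
$$
By Cauchy–Schwarz, the squared $L^2$ norms of the right sides sum to at most $(T_0/T)\sum_r\|v_r\|^2\lesssim A^{-6}$.

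Now put $x'_t=U_{1/(1+\varepsilon)}x_t$. This operator is an average, so all these bounds persist, with noise amplitude $1+\varepsilon$. Evaluate (4.4) at $x'$ for one full interval of that amplitude. Beyond the holding cost, the total is
$$
\lesssim\Lambda A^{-6}+T/\Lambda+TA^{-25}A^{24}+A^5A^4\lesssim T/A .
$$
The value of (4.4) is therefore at most $(1+O(\varepsilon))\nu T$.

**Step 3: approximation by features.** Dropping the Hermite components of $x'_t$ above degree $D$ changes it by at most $2A^{12}(1+\varepsilon)^{-D}\le A^{-100}$ in $L^2$.

Let $F_{r,k}$ be the symmetric coefficient array of degree $k$ in the Wick expansion of $y_r$, viewed as a tensor-valued function of $k$ times. Fix $t_1\le\dots\le t_k\le t_{k+1}=t$. The corresponding coefficient of $x_t$ is $\mathbb EF_{S_t,k}(S_{t_1},\dots,S_{t_k})$, which equals
$$
\sum_{r_1\le\dots\le r_{k+1}\le T_0}p_{t_1}(r_1)\prod_{l=1}^kp_{t_{l+1}-t_l}(r_{l+1}-r_l)\ \frac{p_{T-t}(T_0-r_{k+1})}{p_T(T_0)}\,F_{r_{k+1},k}(r_1,\dots,r_k).
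$$

Replace $p$ by $\tilde p$ in the product over $l$. The result is a linear combination of the time weights in (4.2). Passing from unordered to ordered times introduces multiplicities that depend only on which gaps vanish. These are constant within a feature, since each member of $\mathcal B$ is supported either on $\{0\}$ or on positive integers. We thus obtain a plan.

The sum has at most $(2T)^{k+1}$ terms. In each, the product changes by at most $3\cdot2^kA^{-200D}$, and the other factors have norm at most $2TA^{12}$. Converting a uniform coefficient bound to an $L^2$ bound costs a factor $(k!\,T^k)^{1/2}$. Since $k\le D\le A$, the total change in $x_t'$ is at most $A^{-100}$.

The two approximations change (4.4) by $\lesssim T\Lambda A^{13}A^{-100}$. Finally, apply Lemma 4 with
$$
\varrho=\kappa^{2\log_2T+1}/(1+\varepsilon)\le1/\kappa
$$
to pass from the full interval to the canonical scheme. ∎

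**Proof of Lemma 6.** In the canonical scheme, the number of features at any time is at most
$$
P=(D+1)\,T\,\big(m|\mathcal B|(\log_2T+1)\big)^D .
$$
By (4.1), any polynomial in $A$, $P$ and $3^D$ satisfies (2.2).

**Features.** The functions $\varphi_l$ determine which consecutive times coincide. The Wick monomial in (4.2) factors over the groups of equal times. A forward recursion over these groups evaluates a feature in $O(DT^2)$ steps.

Two features are orthogonal unless they have the same order and the same groups. In that case their inner product is a known constant times a sum with the same chain structure. We can therefore compute the Gram matrix and an orthonormal basis of the features at each time.

Let $Z$ now denote the collection of frames. In these bases, a plan is a coefficient vector $\mathbf c(Z)$ of dimension at most $J(T+1)P$, and
$$
\mathcal J_t=\psi\big(\mathbb E\mathbf c_t(Z)-z\big)+\mathbb E\,G(Z,\mathbf c(Z)).
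$$
Here $\mathbf c_t=x_t$, and $G$ is an expectation over $g$. The function $G(Z,\cdot)$ is differentiable and $2A^{-25}$-strongly convex. The minimizer $\mathbf c^*$ satisfies, almost surely,
$$
\nabla G(Z,\mathbf c^*(Z))+\big(\nabla\psi(\bar x_t(z)-z),0,\dots,0\big)=0. \tag{C.2}
$$
Comparison with the zero plan gives $\|\mathbf c^*\|\le A^{O(1)}(1+|z|)$.

**Sampling frames.** Draw independent copies $Z^1,\dots,Z^S$, and consider the program
$$
\min_{\mathbf c^1,\dots,\mathbf c^S}\ \psi\Big(\frac1S\sum_i\mathbf c^i_t-z\Big)+\frac1S\sum_iG(Z^i,\mathbf c^i). \tag{C.3}
$$
Let $e=S^{-1}\sum_i\mathbf c^*_t(Z^i)-\bar x_t(z)$. Then $\|e\|\le A^{O(1)}(1+|z|)/\sqrt S$. By (C.2), the vectors $\mathbf c^*(Z^i)$ solve (C.3) exactly when $z$ is replaced by $z+e$.

The gradient of $\psi$ is $A^{O(1)}$-Lipschitz. By strong convexity, changing $z+e$ back to $z$ moves the minimizer by at most $A^{O(1)}|e|$ in the norm $(S^{-1}\sum_i|\mathbf c^i|^2)^{1/2}$. For any fixed $k$, some $S=A^{O(1)}$ therefore makes the average first component of the minimizer approximate $\bar x_t(z)$ within $A^{-k}(1+|z|)$ in $L^2$.

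**Solving the sampled program.** Put $Y=1+|z|+\sum_i|Z^i|$. Comparison with zero places the minimizer of (C.3) in a known ball of radius $A^{O(1)}Y$. One draw of $g$ gives an unbiased gradient. By (3.1) and Cauchy–Schwarz, its second moment on the ball is at most $(3^DAP)^{O(1)}Y^2$.

For a $\beta$-strongly convex objective whose stochastic gradients have second moment at most $G_0^2$, projected stochastic gradient descent with steps $1/(\beta i)$ has mean squared error at most $4G_0^2/(\beta^2i)$ at iteration $i$ [22, Lemma 1]. Here $\beta=2A^{-25}/S$. Thus $(3^DAP)^{O(1)}$ iterations give an $L^2$ error of at most $A^{-k}(1+|z|)$.

Finally, project the average first component onto a ball of radius $A^{O(1)}(1+|z|)$ that contains $\bar x_t(z)$. This radius does not depend on $k$. Interpolating between $L^2$ and $L^\infty$, with $k$ large enough, gives the stated $L^4$ bound. ∎

## Appendix D. Proof of Lemma 7

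For $t\ge1$, put $\bar x_t=\bar x_t(z_t)$ and $W_t=(1+V_t(z_t))^{1/2}$. Put $\bar x_0=0$ and $W_0^2=1+\mathcal J_0(0;x)$, where $x$ is the plan of Lemma 5.

The function $V_t$ is convex. Since $z$ enters (4.4) only through $\psi$, the function $(1+V_t)^{1/2}$ has Lipschitz constant at most $\sqrt\Lambda\,|M|\le A^8$. Theorem 3 and Jensen's inequality give $1+V_{t+1}(\bar x_t)\le(1+A^{-30})W_t^2$. Hence
$$
W_{t+1}\le(1+A^{-30})W_t+A^8\big(|x_t-\bar x_t|+|Y_{t+1}|\big).
$$
By (4.3), $|\bar x_t|\le A^{25/2}W_t$. By (2.3), $\|Y_{t+1}\|_4\le1$. Induction with Lemma 6 now yields
$$
\|W_t\|_4\le(t+1)A^9,\qquad\|z_t\|_4\le A^{32},\qquad\|x_t-\bar x_t\|_4\le A^{-67}. \tag{D.1}
$$
In particular, $\|y_t\|_4\lesssim A^{32}$.

Next we compare the observed noise with Gaussian noise. Consider one period with allocation $a$, and start its clock and its martingale at zero. Let $\iota_j(s)=\mu_j(a_js-B_j(s))$ be the lost service, and let $F(s)=K(a^*-a)s+\Xi(s)$. Then
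$$
Q(s)=Q(0)+F(s)+(I-R^\top)\iota(s).
$$
The continuous process $\iota_j$ increases only when $Q_j=0$. Therefore $\iota(\tau)\le R^\top\iota(\tau)+\mathbf 1\sup_s|F(s)|$, and so $|\iota(\tau)|\lesssim\sup_s|F(s)|$. Since $|a-a^*|\le\sqrt\delta$, we obtain $\mathbb E|B-a^*\tau|\lesssim\delta^{-3/2}$, whatever the initial jobcounts.

Lemma 2 gives $\|Y_{t+1}-\sigma\xi_{t+1}\|_1\lesssim\delta^{1/4}$, with $\xi_{t+1}$ independent of $z_t$. Interpolation with the fourth moment gives $\|Y_{t+1}-\sigma\xi_{t+1}\|\lesssim\delta^{1/12}$. Together with (D.1), this shows
$$
\|z_{t+1}-\bar x_t-\sigma\xi_{t+1}\|\le A^{-66}.
$$

Put $c_t=\psi(\bar x_t-z_t)+f_t(\bar x_t)\ge0$. Theorem 3, the Lipschitz bound and (D.1) give
$$
\mathbb Ec_t+\mathbb EW_{t+1}^2\le(1+A^{-30})\,\mathbb EW_t^2+A^{-37}\qquad(t<T).
$$
Also $c_T\le W_T^2$. Iterating and using Lemma 5,
$$
\sum_t\mathbb Ec_t\le(1+A^{-30})^T\big(W_0^2+A^{-27}\big)\le(1+O(\varepsilon))\nu T .
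$$
By (4.3), this proves the first three bounds of the lemma with $\bar x_t$ in place of $x_t$, because $T/\Lambda=A^{-5}$ and $T/\beta_T=A^5$. The last estimate in (D.1) transfers them to $x_t$. ∎
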